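\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\allowdisplaybreaks

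\title[Almost sure blowup for wave maps with additive noise]{Almost sure blowup from arbitrary data for supercritical wave maps with additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study corotational wave maps from $\R^{1+d}$ into $\mathbb S^d$, $d\ge3$, driven by additive Gaussian noise. We prove that every nonzero noise, even one of rank one, causes finite-time blowup with probability one, and that the blowup time has an exponential tail, uniformly in the initial data. This confirms a conjecture of Glogi\'c, Hofmanov\'a and Luongo, who obtained blowup with positive probability for non-degenerate noise. The proof rests on a universal pointwise bound for regular solutions. Without noise, the same bound shows that all finite-energy corotational data of nonzero degree blow up, as conjectured for $d=3$ by Bizo\'n, Chmaj and Tabor.
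\end{abstract}

\maketitle

\section{Introduction}
\noindent Wave maps are the Lorentzian counterpart of harmonic maps. A map $\mathcal U$ from Minkowski space $\R^{1+d}$ into the round sphere $\mathbb S^d$ is a wave map if, in local coordinates on the target,
\begin{equation}\label{eq:WM}
\partial^\mu\partial_\mu\mathcal U^i+\Gamma^i_{jk}(\mathcal U)\,\partial^\mu\mathcal U^j\partial_\mu\mathcal U^k=0,\qquad i=1,\dots,d.
\end{equation}
Shrinking a solution by a factor $\lambda$ multiplies its conserved energy by $\lambda^{d-2}$. For $d\ge3$ the equation is therefore \emph{energy-supercritical}, and singular solutions are known to exist. Much less is known about the following question:
\begin{center}
\emph{Under which circumstances is blowup unavoidable?}
\end{center}

We address it for \emph{corotational} maps, which in normal coordinates have the form $\mathcal U(t,X)=u(t,|X|)X$. For these, \eqref{eq:WM} becomes a scalar equation for the polar angle $\psi(t,r)=ru(t,r)$,
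\begin{equation}\label{eq:psi}
\partial_t^2\psi-\partial_r^2\psi-\frac{d-1}{r}\partial_r\psi+\frac{d-1}{2r^2}\sin(2\psi)=0,\qquad \psi(t,0)=0,
\end{equation}
with energy
\begin{equation}\label{eq:energy}
E=\frac12\int_0^\infty\Big((\partial_t\psi)^2+(\partial_r\psi)^2+\frac{d-1}{r^2}\sin^2\psi\Big)r^{d-1}\,dr.
\end{equation}
If $E<\infty$, then $\psi\to N\pi$ as $r\to\infty$ for an integer $N$. We call $N$ the \emph{degree}; for $d=3$ it is the topological degree of the map. The basic example of blowup is the self-similar solution
\begin{equation}\label{eq:uT}
u_T(t,r)=\frac1{T-t}\Phi\Big(\frac r{T-t}\Big),\qquad \Phi(\rho)=\frac2\rho\arctan\Big(\frac{\rho}{\sqrt{d-2}}\Big),
\end{equation}
see \cite{Sha,TS,BB}. Simulations indicate that $u_T$ describes generic blowup \cite{BCT,BB}. In \cite[Section 4]{BCT}, Bizo\'n, Chmaj and Tabor also conjectured that, for $d=3$, data of nonzero degree always develop singularities.

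Glogi\'c, Hofmanov\'a and Luongo \cite{GHL} approached large data by adding a random force. They proved that a non-degenerate noise leads to blowup via $u_T$ with positive probability, from all sufficiently regular corotational data. They conjectured \cite[Section 1.3]{GHL} that the probability of blowup before time $T$ tends to one as $T\to\infty$. In this paper we prove this conjecture and the conjecture on data of nonzero degree, in all dimensions $d\ge3$.

\subsection{The equation with additive noise}
As in \cite{GHL}, we add to \eqref{eq:WM} a corotational force proportional to $X^i\dot\WW(t,|X|)$, where $\WW$ is a Brownian motion with values in radial functions. With $n=d+2$, the profile $u$ then solves the radial equation on $\R^n$
\begin{equation}\label{eq:SWM}
\begin{cases}
\,\partial_t^2u-\Delta u=n_0(u)+\sigma\dot\WW,\\
\,(u,\partial_tu)|_{t=0}=\mathbf u_0,
\end{cases}
\qquad n_0(u):=\frac{d-1}{2|x|^3}\big(2|x|u-\sin(2|x|u)\big).
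\end{equation}
We have included an amplitude $\sigma>0$ in order to track the strength of the noise. Throughout the paper we fix
\begin{equation}\label{eq:sk}
d\ge3,\qquad \frac d2<s<\frac d2+\frac1{2d},\qquad k>d+2,\quad k\in\N,
\end{equation}
and work in the phase space of \cite{Glo,GHL},
\[
\HH:=\XX\times\YY,\qquad \XX:=\dot H^s_{rad}(\R^n)\cap\dot H^k_{rad}(\R^n),\qquad \YY:=\dot H^{s-1}_{rad}(\R^n)\cap\dot H^{k-1}_{rad}(\R^n).
\]
We state everything for $u$. The translation to the map $\mathcal U$ is given by \cite[Corollary 1.4]{GHL}.

\subsection{The main results}
We use two conditions on the noise, both taken from \cite{GHL}. Assumption \ref{ass:1} below only says that $\WW$ is a Brownian motion in $\YY$. Assumption \ref{ass:2} adds smoothness and non-degeneracy. We first recall the local theory, writing $\mathbf u=(u,\partial_tu)$.

\begin{theorem}[{\cite[Theorem 1.1]{GHL}}]\label{thm:LWP}
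Let Assumption \ref{ass:1} hold and let $\mathbf u_0$ be an $\FF_0$-measurable random variable in $\HH$. Then \eqref{eq:SWM} has a unique maximal mild solution $\mathbf u$. It is progressively measurable, its lifespan $\tau^*>0$ is a stopping time, and almost surely $\mathbf u\in C([0,\tau^*);\HH)$ and
\[
\tau^*=\infty\qquad\text{or}\qquad\limsup_{t\to\tau^*}\norm{\mathbf u(t)}_\HH=\infty.
\]
\end{theorem}

Our main result excludes the first alternative. Elements of $\YY$ are continuous functions, so unless $\WW$ vanishes identically there is a radius $R>0$ with
\begin{equation}\label{eq:active}
\EE\,|\WW_1(R)|^2>0.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:sk}, let $\WW\not\equiv0$ satisfy Assumption \ref{ass:1}, and let $R>0$ satisfy \eqref{eq:active}. There are constants $c\in(0,1)$ and $C>0$, depending only on $d$, $R$ and the law of $\WW$, such that the following holds for every $\sigma>0$ and every $\FF_0$-measurable $\mathbf u_0$ with values in $\HH$.
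\begin{itemize}
\item[i)] The solution of \eqref{eq:SWM} blows up in finite time almost surely. More precisely, for all $t\ge0$,
\begin{equation}\label{eq:tail}
\PP(\tau^*>t)\le q_\sigma^{\lfloor t/(2R)\rfloor},\qquad q_\sigma:=\min\Big\{1-ce^{-C/\sigma^2},\ \frac{C\log(2+\sigma)}{\sigma}\Big\}<1.
\end{equation}
\item[ii)] If Assumption \ref{ass:2} holds, then \eqref{eq:active} is true for every $R>0$. Moreover, for all $0<T_1<T_2$ there is an event of positive probability on which $T_1<\tau^*<T_2$ and
\begin{equation}\label{eq:profile}
u(t,r)=\frac1{\tau^*-t}\big(\Phi+\Upsilon(t)\big)\Big(\frac r{\tau^*-t}\Big)+\sigma z_{T_1}(t,r),\qquad \lim_{t\to\tau^*}\norm{\Upsilon(t)}_\XX=0,
\end{equation}
for $t\in[T_1,\tau^*)$. Here $z_{T_1}$ is the stochastic convolution \eqref{eq:z} started at time $T_1$. In particular, on this event $\mathcal U(t,(\tau^*-t)X)\to\Phi(|X|)X$ locally uniformly as $t\to\tau^*$.
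\end{itemize}
\end{theorem}

\begin{remark}
Part i) improves \cite[Theorem 1.5]{GHL} in three ways. Positive probability becomes probability one. The estimate is quantitative and independent of the data. Finally, the noise may be degenerate: one can take $\WW_t=B_tf$ with a single scalar Brownian motion $B$ and any nonzero $f\in\YY$, for instance one supported in a thin shell far from the origin. Under Assumption \ref{ass:2}, the choice $R=T/2$ gives, for every $T>0$,
\[
\inf_{\mathbf u_0}\PP(\tau^*\le T)>0\qquad\text{and}\qquad\lim_{\sigma\to\infty}\,\inf_{\mathbf u_0}\PP(\tau^*\le T)=1.
\]
\end{remark}

\begin{remark}
Part ii) is the conclusion of \cite[Theorem 1.5, Remark 1.6]{GHL}, without the additional hypothesis $\mathbf u_0\in(\dot H^{s-1}\cap\dot H^{k+2})\times(\dot H^{s-1}\cap\dot H^k)$ made there. It is a modest extension, and its proof uses the stability theorem of \cite{GHL}. That paper also expects blowup to be self-similar almost surely. We do not prove this.
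\end{remark}

The estimate behind Theorem \ref{thm:main} is deterministic. For the unforced equation it gives the following result.

\begin{theorem}\label{thm:det}
Let $d\ge3$ and $T\in(0,\infty]$, and let $\psi\in C^2([0,T)\times[0,\infty))$ solve \eqref{eq:psi}.
\begin{itemize}
\item[i)] We have $|\psi(t,r)|\le\frac52$ whenever $r\le t<T-r$.
\item[ii)] If the initial data have finite energy $E$ and degree $N\ne0$, then $T$ is finite, and
\[
T\le2\left(\frac{2E}{(d-2)\big(|N|\pi-\frac52\big)^2}\right)^{\frac1{d-2}}.
\]
\end{itemize}
\end{theorem}

\subsection{On blowup induced by noise}
For the nonlinear Schr\"odinger equation, de Bouard and Debussche \cite{dBD1,dBD2} showed that non-degenerate noise produces blowup with positive probability; see \cite{FW,MR} for recent related work. Their method, which is also that of \cite{GHL}, is to steer the solution into a set of data known to blow up and then apply a support theorem. The resulting probability depends on the initial state. Repeating the attempt does not by itself give probability one, since the state may leave every compact set, and in a supercritical problem the energy does not control it.

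Almost sure blowup was recently proved by Li, Li, Liu, Oh and Tzvetkov \cite[Proposition 1.1]{LLLOT} for a stochastic quadratic wave equation on the two-dimensional torus. Their argument uses the sign of the nonlinearity and the stationarity of the forcing. In \eqref{eq:psi} the nonlinearity has no sign, the energy is nonnegative, and waves can escape to infinity, so a different mechanism is needed.

\subsection{Earlier work on large (deterministic) wave maps}
Shatah \cite{Sha} constructed the first singular solutions for $d=3$. The closed form \eqref{eq:uT} is due to Turok and Spergel \cite{TS} for $d=3$ and to Bizo\'n and Biernat \cite{BB} for $d\ge4$. The nonlinear stability theory of $u_T$ began with Donninger \cite{Don}; see \cite{Glo} for corotational stability on the whole space in all dimensions, and \cite{DM} for stability without symmetry. For $d\ge7$ there is also blowup that is not self-similar \cite{GIN}. These results concern solutions close to a specific profile. In the other direction, certain large data lead to solutions that are global forward in time \cite{CK,BD}, so size alone does not force blowup.

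For the harmonic map heat flow in dimensions at least three, homotopically nontrivial data of small energy blow up \cite{CD}; the proof relies on a parabolic monotonicity formula. We are not aware of an earlier topological blowup criterion for supercritical wave maps.

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We read \eqref{eq:psi} as an evolution in $r$, starting from the axis $r=0$. The domain of dependence of a point $(t_0,R)$ is then the triangle
\begin{equation}\label{eq:triangle}
\Sigma(t_0,R):=\{(t,r):\ r\ge0,\ |t-t_0|+r\le R\}.
\end{equation}
For static solutions, this evolution is a damped pendulum in the variable $\log r$, as used by J\"ager and Kaul \cite{JK}. A trajectory leaving $0$ loses energy and cannot reach $\pi$. We show that this obstruction survives for time-dependent solutions.

In Section \ref{sec:prelim} we foliate the triangle by hyperbolas and average over them. This turns the linear part of the equation into an ordinary differential operator. The linear tools are classical: the averages are orbital integrals for a Lorentzian metric of constant curvature, cf.~\cite{Hel}, and the resulting representation is Riemann's formula \cite{CH}.

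The averaged nonlinear equation is not closed. In Section \ref{sec:bound} we replace $\sin2\psi$ by a concave majorant, apply Jensen's inequality, and find an explicit invariant region for the resulting differential inequality. This gives $|\psi(t_0,R)|\le\frac52$ for every solution that is regular on the triangle. To include the noise, we subtract the stochastic convolution, following Da Prato and Debussche \cite{DPD}. The value at $(t_0,R)$ is then an explicit linear functional of the noise, up to an error that is logarithmic in the size of the noise and independent of the data.

Section \ref{sec:prob} plays this against causality. The value at $(t_0,R)$ is known at time $t_0$, whereas the linear functional involves the noise up to time $t_0+R$. Thus the solution can survive only if a Gaussian variable independent of the past nearly cancels a quantity that has already been determined. This fails with a probability that is bounded below uniformly in the data. In Section \ref{sec:proof} we iterate in time, and we prove part ii).

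\subsection*{Frequently used conventions}
We set $m:=\frac{d-1}2\ge1$ and $\nu:=m-1\ge0$, and define
\[
\LL:=r^2(\partial_r^2-\partial_t^2)+2mr\partial_r,
\]
so that \eqref{eq:psi} reads $\LL\psi=m\sin2\psi$. The other recurring objects are listed below.
\begin{center}
\begin{tabular}{||l|c|c||}
\hline
Object & Symbol & Definition\\
\hline\hline
Stochastic convolution started at $t_1$ & $\mathbf z_{t_1}$ & \eqref{eq:z}\\ \hline
Hyperbolic variables & $(\eta,\beta)$ & \eqref{eq:coords}\\ \hline
Weight in the averaged equation & $g$ & \eqref{eq:avg}\\ \hline
Average over a hyperbola & $\overline F$ & \eqref{eq:avg}\\ \hline
Riemann functional and its kernel & $\KK$, $K$ & \eqref{eq:K}\\ \hline
\end{tabular}
\end{center}

\subsection{Notation}
Radial functions on $\R^n$ are identified with their profiles in $r=|x|$. Bold letters denote elements of $\HH$, and the corresponding plain letters denote their first components. The spaces $\XX$ and $\YY$ are separable Hilbert spaces in which radial test functions are dense. The free wave group $\mathbf T(t)$ is unitary on $\HH$. For a triangle $\Sigma$ as in \eqref{eq:triangle}, we write $\norm{\cdot}_\Sigma$ for the supremum norm on $\Sigma$, and
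\[
\mathcal A(\Sigma):=\{\phi\in C^2(\Sigma):\ \phi=0\text{ on }\{r=0\}\},
\]
where derivatives are continuous up to the boundary. Finally, $x_+=\max\{x,0\}$.

\section{Preliminaries}\label{sec:prelim}
\noindent In Section \ref{sec:physical} we state the assumptions on the noise and check that mild solutions are classical once the stochastic convolution is removed. Section \ref{sec:hyp} contains the linear theory on a triangle.

\subsection{Analysis in physical variables: noise and regularity}\label{sec:physical}
Let $(\Omega,\FF,(\FF_t)_{t\ge0},\PP)$ be a filtered probability space satisfying the usual conditions. Let $(B^j)_{j\ge1}$ be independent standard Brownian motions which are adapted, and whose increments after time $t$ are jointly independent of $\FF_t$. The following are \cite[Assumptions 2.1 and 2.4]{GHL}, written in terms of a series expansion.

\begin{assumption}\label{ass:1}
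We have $\WW_t=\sum_jB^j_tf_j$, where $f_j\in\YY$ and $\sum_j\norm{f_j}_\YY^2<\infty$.
\end{assumption}

\begin{assumption}\label{ass:2}
In addition, the sequence $(f_j)$ is square summable in $H^{k+\frac{n+1}2}_{rad}(\R^n)$, and its span is dense in that space.
\end{assumption}

Condition \eqref{eq:active} means that $f_j(R)\ne0$ for some $j$. For $t_1\ge0$ we define
\begin{equation}\label{eq:z}
\mathbf z_{t_1}(t):=\int_{t_1}^t\mathbf T(t-t')(0,d\WW_{t'}),\qquad \mathbf I_{t_1}[F](t):=\int_{t_1}^t\mathbf T(t-t')(0,F(t'))\,dt',
\end{equation}
and extend both by zero to $t<t_1$. Under Assumption \ref{ass:1}, $\mathbf z_{t_1}$ is a centered Gaussian process with continuous paths in $\HH$, and it is independent of $\FF_{t_1}$; see \cite{DPZ}. By \cite[Lemma 2.2]{GHL}, the map $n_0:\XX\to\YY$ is Lipschitz on bounded sets. By the group property, the mild solution satisfies almost surely
\begin{equation}\label{eq:mild}
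\mathbf u(t)=\mathbf T(t-t_1)\mathbf u(t_1)+\mathbf I_{t_1}[n_0(u)](t)+\sigma\mathbf z_{t_1}(t),\qquad t_1\le t<\tau^*.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $\mathbf v_1\in\HH$, $F\in C([t_1,t_2];\YY)$ and $\mathbf v(t)=\mathbf T(t-t_1)\mathbf v_1+\mathbf I_{t_1}[F](t)$. Then $\phi:=rv$ belongs to $C^2([t_1,t_2]\times[0,\infty))$, vanishes at $r=0$, and satisfies
\[
\LL\phi=2m\phi-r^3F.
\]
\end{lemma}

\begin{proof}
Since $s<\frac n2$ and $k>\frac n2+2$, the Cauchy--Schwarz inequality in Fourier space gives $\XX\hookrightarrow C_b^2(\R^n)$ and $\YY\hookrightarrow C^1_b(\R^n)$. The function $\mathbf v=(v,\hat v)$ is continuous in $\HH$, and $\partial_tv=\hat v$, $\partial_t\hat v=\Delta v+F$ in the sense of distributions. Hence all space-time derivatives of $v$ of order at most two are continuous. Since $n-1=2m+2$,
\[
\LL(rv)=r^3\Big(\partial_r^2v+\frac{2m+2}r\partial_rv-\partial_t^2v\Big)+2mrv=-r^3F+2m\phi.\qedhere
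\]
\end{proof}

\subsection{Analysis in hyperbolic variables: averaged dynamics}\label{sec:hyp}
Fix $\Sigma=\Sigma(t_0,R)$. For $\eta>0$ and $\beta\in\R$ let
\begin{equation}\label{eq:coords}
r=\frac RD,\qquad t=t_0+\frac{R\sinh\eta\sinh\beta}{D},\qquad D:=\cosh\eta+\sinh\eta\cosh\beta.
\end{equation}
Note that $D\ge e^\eta$, so that $r\le Re^{-\eta}$.

\begin{lemma}\label{lem:coords}
The map \eqref{eq:coords} is a diffeomorphism from $(0,\infty)\times\R$ onto the interior of $\Sigma$. Moreover,
\begin{gather}
\cosh\eta=\frac{R^2+r^2-(t-t_0)^2}{2Rr},\qquad \frac{dt\,dr}{r^2}=\sinh\eta\,d\eta\,d\beta,\label{eq:area}\\
r^2(\partial_r^2-\partial_t^2)=\partial_\eta^2+\coth\eta\,\partial_\eta-\frac1{\sinh^2\eta}\partial_\beta^2.\label{eq:box}
\end{gather}
\end{lemma}

\begin{proof}
By translation and scaling we may take $t_0=0$ and $R=1$. The image lies in the interior of $\Sigma$, because $D(1-r\mp t)=\cosh\eta-1+e^{\mp\beta}\sinh\eta>0$. For an interior point $(t,r)$ set
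\[
Y_0=\frac{1+r^2-t^2}{2r},\qquad Y_1=\frac{1-r^2+t^2}{2r},\qquad Y_2=\frac tr.
\]
Then $Y_0>1$, $Y_1>0$ and $Y_0^2-Y_1^2+Y_2^2=1$. Hence there is a unique pair $(\eta,\beta)$, depending smoothly on $(t,r)$, with
\[
(Y_0,Y_1,Y_2)=(\cosh\eta,\ \sinh\eta\cosh\beta,\ \sinh\eta\sinh\beta).
\]
As $Y_0+Y_1=1/r$ and $Y_2=t/r$, this inverts \eqref{eq:coords}. Computing $-dY_0^2+dY_1^2-dY_2^2$ in both sets of variables gives
\[
\frac{dr^2-dt^2}{r^2}=d\eta^2-\sinh^2\eta\,d\beta^2.
\]
The remaining identities express the volume element and the wave operator of this metric.
\end{proof}

We need the Legendre functions $P_\nu$ and $Q_\nu$ of degree $\nu\ge0$, for which we refer to \cite[Chapter 14]{NIST}. They are given by the integrals of Laplace and Heine,
\begin{align}
P(\eta)&:=P_\nu(\cosh\eta)=\frac1\pi\int_0^\pi(\cosh\eta+\sinh\eta\cos\vartheta)^\nu\,d\vartheta,\label{eq:P}\\
Q(\eta)&:=Q_\nu(\cosh\eta)=\frac12\int_\R D^{-\nu-1}\,d\beta.\label{eq:Q}
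\end{align}
Both solve $(\sinh\eta\,y')'=\nu(\nu+1)\sinh\eta\,y$, and
\begin{equation}\label{eq:wronsk}
\sinh\eta\,(P'Q-PQ')=1,\qquad \lim_{\eta\to0}\frac{Q_\nu(\cosh\eta)}{\log(1/\eta)}=1.
\end{equation}
The integrals show that $\frac12\le P\le e^{\nu\eta}$ and that $Q\to0$ as $\eta\to\infty$. For $F\in C(\Sigma)$ we define
\begin{equation}\label{eq:avg}
\overline F(\eta):=\frac1{2Q(\eta)}\int_\R F\,D^{-m}\,d\beta,\qquad g(\eta):=\sinh\eta\,P(\eta)Q(\eta).
\end{equation}
By \eqref{eq:Q}, $\overline F(\eta)$ is the mean of $F$ with respect to a probability measure carried by $\Sigma\cap\{r\le Re^{-\eta}\}$. The next lemma is where supercriticality enters.

\begin{lemma}\label{lem:g}
For all $d\ge3$ and $\eta>0$ we have $0<g(\eta)\le m^{-1/2}$.
\end{lemma}

\begin{proof}
If $d=3$, then $m=1$, $P=1$ and $Q=\log\coth(\eta/2)$. Thus $\sinh Q=1/\sinh\eta$, and $g=Q/\sinh Q\le1$.

Let $d\ge4$. Put $b=1-e^{-2\eta}$ and $J_l=\int_0^{\pi/2}\cos^l\vartheta\,d\vartheta$. For $\vartheta\in[0,\pi]$ and $\beta\in\R$,
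\begin{align*}
\cosh\eta+\sinh\eta\cos\vartheta&=e^\eta\big(1-b\sin^2(\vartheta/2)\big)\le e^\eta(1-b\vartheta^2/\pi^2),\\
D&=e^\eta\big(1+b\sinh^2(\beta/2)\big)\ge e^\eta(1+b\beta^2/4).
\end{align*}
Inserting these bounds into \eqref{eq:P} and \eqref{eq:Q} gives
\[
P\le\frac{e^{\nu\eta}}{\sqrt b}\int_0^1(1-x^2)^\nu dx=\frac{e^{\nu\eta}}{\sqrt b}J_{d-2},\qquad
Q\le\frac{2e^{-m\eta}}{\sqrt b}\int_0^\infty\frac{dx}{(1+x^2)^m}=\frac{2e^{-m\eta}}{\sqrt b}J_{d-3}.
\]
Since $2e^{-\eta}\sinh\eta=b$, Wallis' identity yields $g\le J_{d-2}J_{d-3}=\frac\pi{2(d-2)}$. Therefore
\[
mg^2\le\frac{\pi^2(d-1)}{8(d-2)^2}\le\frac{3\pi^2}{32}<1.\qedhere
\]
\end{proof}

For $F\in C(\Sigma)$ we set
\begin{equation}\label{eq:K}
\begin{gathered}
\KK[F]:=\int_0^\infty g\overline F\,d\eta=\iint_\Sigma KF\,dt\,dr,\\
K(t,r):=\frac1{2r^2}\Big(\frac rR\Big)^mP_\nu\Big(\frac{R^2+r^2-(t-t_0)^2}{2Rr}\Big).
\end{gathered}
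\end{equation}
The two expressions agree by \eqref{eq:area}. They converge absolutely, by the first of the estimates
\begin{equation}\label{eq:Kbounds}
0<K\le\frac1{2Rr},\qquad|\partial_tK|\le\frac{\nu(\nu+1)|t-t_0|}{2R^2r^2}.
\end{equation}
The first estimate follows from $P\le e^{\nu\eta}\le(R/r)^\nu$. For the second, Legendre's equation gives $(x^2-1)P_\nu'(x)=\nu(\nu+1)\int_1^xP_\nu$. Hence $P_\nu$ is nondecreasing on $[1,\infty)$, and $0\le P_\nu'\le\nu(\nu+1)P_\nu$ there.

\begin{proposition}\label{prop:avg}
Let $\phi\in\mathcal A(\Sigma)$. Then $\overline\phi\in C^2(0,\infty)$, and $H:=\overline\phi-g\,\overline\phi{}'$ satisfies
\begin{equation}\label{eq:ODE}
-g\,\overline\phi{}'=H-\overline\phi,\qquad -H'=g\,\overline{\LL\phi}.
\end{equation}
Both $\overline\phi$ and $H$ tend to $0$ as $\eta\to\infty$, and to $\phi(t_0,R)$ as $\eta\to0$. In particular,
\begin{equation}\label{eq:riemann}
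\phi(t_0,R)=\KK[\LL\phi].
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The differential equations.} Let $v=(r/R)^m\phi=D^{-m}\phi$. Since $m(m-1)=\nu(\nu+1)$,
\begin{equation}\label{eq:conj}
r^2(\partial_r^2-\partial_t^2)v-\nu(\nu+1)v=D^{-m}\LL\phi.
\end{equation}
Let $\eta$ range over a compact subset of $(0,\infty)$. Then $D$ is comparable to $e^{|\beta|}$, and all derivatives of $D$ and of $\sinh\eta\sinh\beta$ are $O(D)$. Hence the derivatives of $t$ and $r$ with respect to $(\eta,\beta)$ are bounded, and the derivatives of $v$ of order at most two are $O(e^{-m|\beta|})$. We may thus insert \eqref{eq:box} into \eqref{eq:conj}, integrate in $\beta$, and take the $\eta$-derivatives out of the integral. The term $\partial_\beta^2v$ integrates to zero. For $V:=\frac12\int_\R v\,d\beta=Q\overline\phi$ we obtain
\[
(\sinh\eta\,V')'-\nu(\nu+1)\sinh\eta\,V=\sinh\eta\,Q\,\overline{\LL\phi}.
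\]
By \eqref{eq:wronsk} we have $H=\sinh\eta\,(P'V-PV')$. Differentiating and using the equation for $P$ gives $H'=-g\,\overline{\LL\phi}$. The first equation in \eqref{eq:ODE} is the definition of $H$.

\emph{Step 2: The limits.} As $\phi\in\mathcal A(\Sigma)$, both $\phi$ and $\LL\phi$ are $O(r)$. Therefore $\overline\phi$ and $\overline{\LL\phi}$ are $O(e^{-\eta})$. In particular $\overline\phi\to0$ as $\eta\to\infty$. Next, $\phi$ is Lipschitz and $|t-t_0|\le R-r=R(1-D^{-1})$ on $\Sigma$. By \eqref{eq:Q} and \eqref{eq:wronsk},
\[
|\overline\phi(\eta)-\phi(t_0,R)|\le C_\phi\Big(1-\frac{Q_{\nu+1}(\cosh\eta)}{Q_\nu(\cosh\eta)}\Big)\to0\qquad\text{as }\eta\to0.
\]
By Lemma \ref{lem:g}, $H'$ is integrable on $(0,\infty)$, so $H$ has finite limits at both ends. Finally,
\[
\overline\phi=\frac{V/P}{Q/P},\qquad H=\frac{(V/P)'}{(Q/P)'}.
\]
As $\eta\to0$ we have $Q/P\to\infty$, and as $\eta\to\infty$ both $V/P$ and $Q/P$ tend to zero. By l'H\^opital's rule, $H$ and $\overline\phi$ have the same limits. Integrating $H'$ gives \eqref{eq:riemann}.
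\end{proof}

From now on we extend $H$ continuously by $H(0):=\phi(t_0,R)$.

\section{A universal bound for corotational wave maps}\label{sec:bound}
\noindent This section is entirely deterministic. Its main result is the following estimate, in which no norm of the solution appears.

\begin{theorem}\label{thm:bound}
Let $d\ge3$ and $\Sigma=\Sigma(t_0,R)$. Suppose that $\phi\in\mathcal A(\Sigma)$ satisfies
\begin{equation}\label{eq:approx}
|\LL\phi-m\sin2\phi|\le\frac m{200}
\end{equation}
on $\Sigma$. Then $|\phi|\le\frac52$ on $\Sigma$.
\end{theorem}

\subsection{An invariant region}
We first show that the bound $\frac{5\pi}6>\frac52$ improves itself.

\begin{lemma}\label{lem:invariant}
Let $\phi\in\mathcal A(\Sigma)$ and $\eta_0\ge0$. Suppose that \eqref{eq:approx} and $|\phi|\le\frac{5\pi}6$ hold on $\Sigma\cap\{r\le Re^{-\eta_0}\}$. Then the function $H$ of Proposition \ref{prop:avg} satisfies $|H|\le\frac52$ on $[\eta_0,\infty)$.
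\end{lemma}

\begin{proof}
The hypotheses are invariant under $\phi\mapsto-\phi$, so it suffices to bound $H$ from above.

\emph{Step 1: A closed differential inequality.} Put
\[
\kappa:=\frac\pi3+\frac{\sqrt3}2-1\in(0.913,\,0.914),\qquad a:=\frac{201}{200}.
\]
The function $\theta+\sin2\theta$ has its local maxima at $\frac\pi3+\pi\mathbb Z$, and its value at $\frac\pi3$ is $1+\kappa$. Its value at $\frac{5\pi}6$ is $\frac{5\pi}6-\frac{\sqrt3}2<1.76<1+\kappa$. Hence it is at most $1+\kappa$ on $(-\infty,\frac{5\pi}6]$. Together with $\sin2\theta\le1$, this gives
\[
\sin2\theta\le1-(\theta-\kappa)_+\qquad\text{for all }\theta\le\tfrac{5\pi}6.
\]
The right-hand side is concave. By \eqref{eq:approx} and Jensen's inequality,
\[
\overline{\LL\phi}\le m\big(a-(\overline\phi-\kappa)_+\big)\qquad\text{on }(\eta_0,\infty).
\]
Set $x=(\overline\phi-\kappa)/a$ and $y=(H-\kappa)/a$. By \eqref{eq:ODE} and Lemma \ref{lem:g}, on $(\eta_0,\infty)$ we have
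\begin{equation}\label{eq:xy}
-gx'=y-x,\qquad -gy'\le mg^2(1-x_+)\le(1-x_+)_+.
\end{equation}

\emph{Step 2: The barrier.} Consider the nondecreasing $C^1$ function
\[
\Gamma(x):=\begin{cases}1+x,&x\le0,\\ 1+x-\frac7{16}x^2,&0\le x\le\frac87,\\ \frac{11}7,&x\ge\frac87.\end{cases}
\]
We claim that
\begin{equation}\label{eq:barrier}
\Gamma'(x)\big(\Gamma(x)-x\big)\ge(1-x_+)_+\qquad\text{for all }x\in\R.
\end{equation}
For $x\le0$ both sides equal $1$, and for $x\ge\frac87$ both vanish. For $0\le x\le\frac87$ the left-hand side is
\[
\Big(1-\frac78x\Big)\Big(1-\frac7{16}x^2\Big)=1-x+\frac x8\Big(1-\frac74x\Big)^2.
\]
The first form shows that it is nonnegative, and the second that it is at least $1-x$. This proves \eqref{eq:barrier}.

Let $h:=y-\Gamma(x)$. From \eqref{eq:xy} and \eqref{eq:barrier},
\[
-gh'\le(1-x_+)_+-\Gamma'(x)\big(\Gamma(x)-x+h\big)\le-\Gamma'(x)h.
\]
Thus $h'\ge0$ wherever $h>0$. If $h(\eta_1)>0$ for some $\eta_1>\eta_0$, it follows that $h\ge h(\eta_1)$ on $[\eta_1,\infty)$. This is impossible, since $x,y\to-\kappa/a<0$ and hence $h\to-1$ as $\eta\to\infty$. Therefore $y\le\Gamma(x)\le\frac{11}7$, that is,
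\[
H\le\kappa+\tfrac{11}7a<0.914+1.580<\tfrac52\qquad\text{on }(\eta_0,\infty).
\]
The endpoint $\eta_0$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
For $(t',r')\in\Sigma$ with $r'>0$ we have
\begin{equation}\label{eq:nested}
\Sigma(t',r')\subset\Sigma\cap\{r\le r'\}.
\end{equation}
If $|\phi|\le\frac{5\pi}6$ on $\Sigma(t',r')$, then Lemma \ref{lem:invariant}, applied to this triangle with $\eta_0=0$, gives $|\phi(t',r')|\le\frac52$. It therefore suffices to show that the compact set $\{|\phi|\ge\frac{5\pi}6\}$ is empty.

Suppose it is not, and pick a point $(t',r')$ in it with minimal $r'$. Then $r'>0$, because $\phi$ vanishes on the axis. By minimality and continuity, $|\phi|\le\frac{5\pi}6$ on $\Sigma(t',r')$. Hence $|\phi(t',r')|\le\frac52<\frac{5\pi}6$, a contradiction.
\end{proof}

\subsection{Large perturbations}
The perturbation caused by the noise is not small. It does, however, vanish on the axis, so Theorem \ref{thm:bound} still applies close to the axis. For $y\ge0$ define
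\begin{equation}\label{eq:Lambda}
\Lambda(y):=\tfrac52+2\sqrt m\,\log(2+800Ry).
\end{equation}

\begin{proposition}\label{prop:log}
Let $\Sigma=\Sigma(t_0,R)$ and $z\in C(\Sigma)$. If $\phi\in\mathcal A(\Sigma)$ satisfies
\begin{equation}\label{eq:perturbed}
\LL\phi=m\sin(2\phi+2rz)-2mrz,
\end{equation}
then
\[
\big|\phi(t_0,R)+2m\KK[rz]\big|\le\Lambda(\norm z_\Sigma).
\]
\end{proposition}

\begin{proof}
Let $\eta_0=\log(2+800R\norm z_\Sigma)$ and $\Sigma_0=\Sigma\cap\{r\le Re^{-\eta_0}\}$. On $\Sigma_0$ we have $|rz|\le\frac1{800}$, and so
\[
|\LL\phi-m\sin2\phi|\le4m|rz|\le\frac m{200}.
\]
By \eqref{eq:nested}, Theorem \ref{thm:bound} applies to every triangle $\Sigma(t',r')$ with $(t',r')\in\Sigma_0$ and $r'>0$. Hence $|\phi|\le\frac52$ on $\Sigma_0$. Lemma \ref{lem:invariant}, applied to $\Sigma$, now gives $|H(\eta_0)|\le\frac52$. Integrating $H'$ over $(0,\eta_0)$ and using \eqref{eq:perturbed} and \eqref{eq:K}, we find
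\[
\phi(t_0,R)+2m\KK[rz]=H(\eta_0)+m\int_0^{\eta_0}g\,\overline{\sin(2\phi+2rz)}\,d\eta+2m\int_{\eta_0}^\infty g\,\overline{rz}\,d\eta.
\]
We have $mg\le\sqrt m$ and $|\overline{rz}|\le Re^{-\eta}\norm z_\Sigma$. The right-hand side is thus bounded in absolute value by $\frac52+\sqrt m\,(\eta_0+\frac1{400})$. Since $\eta_0\ge\log2$, the claim follows.
\end{proof}

\subsection{Blowup for data of nonzero degree}
\begin{proof}[Proof of Theorem \ref{thm:det}]
If $0<r\le t<T-r$, then $\Sigma(t,r)\subset[0,T)\times[0,\infty)$, and part i) follows from Theorem \ref{thm:bound}.

For part ii), write \eqref{eq:energy} as $\int_0^\infty e\,r^{d-1}dr$. Then
\[
\partial_t(r^{d-1}e)=\partial_r(r^{d-1}\partial_t\psi\,\partial_r\psi),\qquad|\partial_t\psi\,\partial_r\psi|\le e.
\]
Integrating over truncated backward light cones and letting their radius tend to infinity shows that the energy at each time $t\in[0,T)$ is at most $E$. By the Cauchy--Schwarz inequality,
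\begin{equation}\label{eq:radial}
|\psi(t,r')-\psi(t,r)|^2\le\frac{2E}{(d-2)r^{d-2}},\qquad 0<r<r'.
\end{equation}
In particular $\psi(t,r')$ has a limit as $r'\to\infty$. This limit equals $N\pi$ for every $t$, because $\psi(t)-\psi(0)$ has norm at most $t\sqrt{2E}$ in $L^2(r^{d-1}dr)$. Now let $0<t<T/2$. Part i) gives $|\psi(t,t)|\le\frac52$. Taking $r=t$ and $r'\to\infty$ in \eqref{eq:radial}, we obtain
\[
\Big(|N|\pi-\frac52\Big)^2\le\frac{2E}{(d-2)t^{d-2}}.
\]
As $t<T/2$ was arbitrary, the bound on $T$ follows.
\end{proof}

\section{Uniform probability of blowup for stochastic corotational wave maps}\label{sec:prob}
\noindent We now show that on each time interval of length $2R$ the solution has a definite chance of blowing up, whatever its state at the beginning of the interval.

\begin{theorem}\label{thm:step}
Let Assumption \ref{ass:1} and \eqref{eq:active} hold. There are $c\in(0,1)$ and $C>0$, depending only on $d$, $R$ and the law of $\WW$, such that for all $\sigma>0$, all $t_1\ge0$ and all $\FF_0$-measurable $\mathbf u_0$ in $\HH$,
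\[
\PP(\tau^*>t_1+2R\mid\FF_{t_1})\le q_\sigma\qquad\text{almost surely},
\]
with $q_\sigma$ as in \eqref{eq:tail}.
\end{theorem}

Throughout this section we put $t_0=t_1+R$ and $\Sigma=\Sigma(t_0,R)$, and we write $z$ for the restriction of $z_{t_1}$ to $\Sigma$. It is a centered Gaussian random variable in $C(\Sigma)$.

\subsection{The contribution of the future noise}
The next lemma isolates one Gaussian coordinate of the noise after time $t_0$ that is detected by $\KK$.

\begin{lemma}\label{lem:gauss}
There are a deterministic function $z_*\in C(\Sigma)$ and a standard normal random variable $\xi$ such that, with $z^\perp:=z-\xi z_*$, the following hold:
\begin{itemize}
\item[i)] $\ell:=2m\KK[rz_*]>0$;
\item[ii)] $\xi$ is independent of the $\sigma$-algebra $\mathcal G$ generated by $\FF_{t_0}$ and $z^\perp$;
\item[iii)] $z^\perp$ is independent of $\FF_{t_1}$.
\end{itemize}
The numbers $\ell$ and $\norm{z_*}_\Sigma$, and the laws of $\norm z_\Sigma$ and $\|z^\perp\|_\Sigma$, do not depend on $t_1$.
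\end{lemma}

\begin{proof}
\emph{Step 1: Choice of $z_*$.} By \eqref{eq:active} there is an index $j$ such that $f:=f_j$ satisfies $f(R)\ne0$. Define
\[
G(\theta):=\int_0^{R-\theta}K(t_0+\theta,r)\,r^3f(r)\,dr,\qquad0\le\theta\le R.
\]
This function is continuous and does not depend on $t_0$. By \eqref{eq:Kbounds} and $K(t_0,R)=1/(2R^2)$, as $\theta\to0$,
\[
G(\theta)-G(0)=O(\theta^2)-\int_{R-\theta}^RK(t_0,r)\,r^3f(r)\,dr=-\tfrac12Rf(R)\,\theta+o(\theta).
\]
So $G$ is not identically zero. Choose $\chi\in C_c^\infty(0,R)$ with $\int\chi^2=1$ and $\int\chi G>0$, and set
\[
F(t,r):=\chi(t-t_0)f(r),\qquad\mathbf z_*:=\mathbf I_{t_1}[F],\qquad\xi:=\int_{t_0}^{t_0+R}\chi(t-t_0)\,dB^j_t.
\]
By Lemma \ref{lem:reg}, $rz_*\in\mathcal A(\Sigma)$ and $\LL(rz_*)=2mrz_*-r^3F$. Moreover $z_*$ vanishes for $t\le t_0$, and in particular at $(t_0,R)$. Hence \eqref{eq:riemann} gives
\[
2m\KK[rz_*]=\KK[r^3F]=\int_0^R\chi G\,d\theta>0.
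\]

\emph{Step 2: Independence.} Write $z=z^-+z_{t_0}$. The function $z^-$ is the first component of $\int_{t_1}^{t\wedge t_0}\mathbf T(t-t')(0,d\WW_{t'})$, and so it is $\FF_{t_0}$-measurable. By It\^o's isometry, $\EE\xi^2=1$ and
\[
\EE[\xi\,z_{t_0}(t,r)]=z_*(t,r)\qquad\text{for all }(t,r)\in\Sigma.
\]
Thus $\xi$ and $z_{t_0}-\xi z_*$ are jointly Gaussian and uncorrelated, hence independent. The pair is also independent of $\FF_{t_0}$, as it is built from increments after time $t_0$. Since $z^\perp=z^-+(z_{t_0}-\xi z_*)$, this proves ii). Both $z$ and $\xi$ are built from increments after time $t_1$, which gives iii). The last assertion follows from the stationarity of the increments.
\end{proof}

\subsection{The probability of survival}
\begin{proof}[Proof of Theorem \ref{thm:step}]
Let $S:=\{\tau^*>t_1+2R\}$.

\emph{Step 1: A necessary condition for survival.} On $S$, we apply Lemma \ref{lem:reg} to $\mathbf u-\sigma\mathbf z_{t_1}$, using \eqref{eq:mild}. It shows that $\phi:=r(u-\sigma z)$ belongs to $\mathcal A(\Sigma)$, and that
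\[
\LL\phi=2m\phi-m\big(2ru-\sin(2ru)\big)=m\sin(2\phi+2\sigma rz)-2m\sigma rz.
\]
This is \eqref{eq:perturbed} with $\sigma z$ in place of $z$. Define
\[
A:=1_{\{\tau^*>t_0\}}\,R\,\big(u(t_0,R)-\sigma z(t_0,R)\big)+2m\sigma\KK[rz^\perp].
\]
The first term is $\FF_{t_0}$-measurable, so $A$ is $\mathcal G$-measurable. Proposition \ref{prop:log} gives
\begin{equation}\label{eq:survive}
|A+\sigma\ell\xi|\le\Lambda(\sigma\norm z_\Sigma)\qquad\text{almost surely on }S.
\end{equation}

\emph{Step 2: The first bound.} Choose $M$ with $\PP(\|z^\perp\|_\Sigma\le M)\ge\frac12$, and put $M_1=M+\norm{z_*}_\Sigma$. Since $\Lambda$ grows logarithmically, there is $y_0>0$ such that $\ell y>\Lambda(M_1y)$ for all $y\ge y_0$. Let $\iota=1$ if $A\ge0$ and $\iota=-1$ otherwise, and consider the event
\[
S':=\big\{\|z^\perp\|_\Sigma\le M,\ \ \iota\xi\ge\max\{1,y_0/\sigma\}\big\}.
\]
On $S'$ we have $\norm z_\Sigma\le M_1|\xi|$ and $\sigma|\xi|\ge y_0$. Therefore
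\[
|A+\sigma\ell\xi|\ge\ell\sigma|\xi|>\Lambda(M_1\sigma|\xi|)\ge\Lambda(\sigma\norm z_\Sigma).
\]
By \eqref{eq:survive}, $S\cap S'$ is a null set. We condition first on $\mathcal G$ and then on $\FF_{t_1}\subset\mathcal G$. Lemma \ref{lem:gauss} and the symmetry of $\xi$ give
\[
\PP(S'\mid\FF_{t_1})=\PP\big(\|z^\perp\|_\Sigma\le M\big)\,\PP\big(\xi\ge\max\{1,y_0/\sigma\}\big)\ge ce^{-y_0^2/\sigma^2}.
\]
Here we used that $e^{x^2}\PP(\xi\ge x)$ is bounded below on $[0,\infty)$ by a positive constant. Hence $\PP(S\mid\FF_{t_1})\le1-ce^{-C/\sigma^2}$ for any $C\ge y_0^2$.

\emph{Step 3: The second bound.} By \eqref{eq:survive}, up to a null set,
\[
S\subset\{\norm z_\Sigma>\sigma\}\cup\{|A+\sigma\ell\xi|\le\Lambda(\sigma^2)\}.
\]
The first event is independent of $\FF_{t_1}$, and $\EE\norm z_\Sigma<\infty$ by Fernique's theorem. Given $\mathcal G$, the second event confines $\xi$ to an interval of length $2\Lambda(\sigma^2)/(\sigma\ell)$. The density of $\xi$ is less than $\frac12$, so
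\[
\PP(S\mid\FF_{t_1})\le\frac{\EE\norm z_\Sigma}\sigma+\frac{\Lambda(\sigma^2)}{\sigma\ell}\le\frac{C\log(2+\sigma)}\sigma
\]
for $C$ large enough. None of the constants depends on $t_1$, $\sigma$ or $\mathbf u_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Almost sure blowup}
Let $l\ge0$ be an integer. The event $\{\tau^*>2lR\}$ belongs to $\FF_{2lR}$ and contains $\{\tau^*>2(l+1)R\}$. By Theorem \ref{thm:step},
\[
\PP\big(\tau^*>2(l+1)R\big)=\EE\Big[1_{\{\tau^*>2lR\}}\,\PP\big(\tau^*>2(l+1)R\mid\FF_{2lR}\big)\Big]\le q_\sigma\,\PP(\tau^*>2lR).
\]
Induction gives \eqref{eq:tail}, and letting $t\to\infty$ gives $\PP(\tau^*=\infty)=0$. This proves part i).

\subsection{Self-similar blowup}
Let Assumption \ref{ass:2} hold. For each $R>0$, evaluation at $R$ is a nonzero continuous functional on $H^{k+\frac{n+1}2}_{rad}(\R^n)$. It cannot vanish on all the $f_j$, so \eqref{eq:active} holds. For the remaining claim we follow the scheme of \cite{dBD1,GHL}. We use the following stability result, stated here for radial profiles. We write $\mathbf u_T=(u_T,\partial_tu_T)$.

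\begin{theorem}[{\cite[Theorem 3.1]{GHL}}]\label{thm:stab}
Let Assumption \ref{ass:2} hold and let $\sigma,T>0$. There is $\eps>0$ with the following property. If $\mathbf u_0$ is $\FF_0$-measurable and $\PP(\norm{\mathbf u_0-\mathbf u_T(0)}_\HH<\eps)>0$, then with positive probability $0<\tau^*<2T$ and \eqref{eq:profile} holds with $T_1=0$.
\end{theorem}

The additional regularity of the data in \cite{GHL} is needed only for the irreducibility result \cite[Theorem 4.1]{GHL}. We remove it by choosing a controlled trajectory that differs from the free evolution by a smooth function.

\begin{proposition}\label{prop:irred}
Let Assumption \ref{ass:2} hold. For every $\FF_0$-measurable $\mathbf u_0$ in $\HH$, every $\mathbf u_1\in\HH$ and all $\sigma,T_1,\eps>0$,
\[
\PP\big(\tau^*>T_1,\ \norm{\mathbf u(T_1)-\mathbf u_1}_\HH<\eps\big)>0.
\]
\end{proposition}

\begin{proof}
Let $\mathbf a$ be a point in the support of the law of $\mathbf u_0$. Choose radial test functions $p_0,p_1$ with
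\[
\norm{\mathbf T(T_1)\mathbf a+(p_0,p_1)-\mathbf u_1}_\HH<\eps/2.
\]
Let $\vartheta$ be a smooth function of $t$ that vanishes near $0$ and equals $1$ near $T_1$. Define
\[
p(t):=\vartheta(t)\big(p_0+(t-T_1)p_1\big),\qquad\mathbf v(t):=\mathbf T(t)\mathbf a+(p,\partial_tp)(t),
\]
and $F:=(\partial_t^2-\Delta)p-n_0(v)$. Then $F\in C([0,T_1];\YY)$, $\norm{\mathbf v(T_1)-\mathbf u_1}_\HH<\eps/2$, and
\begin{equation}\label{eq:control}
\mathbf v(t)=\mathbf T(t)\mathbf a+\mathbf I_0[n_0(v)](t)+\mathbf I_0[F](t).
\end{equation}

The support of the Gaussian variable $\sigma\mathbf z_0$ in $C([0,T_1];\HH)$ is the closure of its Cameron--Martin space \cite[Theorem 3.6.1]{Bog}. That space contains $\mathbf I_0[\sum_j\chi_jf_j]$ for all finite sums with $\chi_j\in C([0,T_1])$. The span of the $f_j$ is dense in $\YY$, because $H^{k+\frac{n+1}2}_{rad}(\R^n)$ embeds continuously and densely into $\YY$. Hence these sums are dense in $C([0,T_1];\YY)$, and $\mathbf I_0[F]$ lies in the support. As $\mathbf z_0$ is independent of $\FF_0$, the event
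\[
\Omega_\delta:=\Big\{\norm{\mathbf u_0-\mathbf a}_\HH<\delta,\ \sup_{[0,T_1]}\norm{\sigma\mathbf z_0-\mathbf I_0[F]}_\HH<\delta\Big\}
\]
has positive probability for every $\delta>0$.

Let $L$ be a Lipschitz constant for $n_0$ on the ball of radius $1+\sup_{[0,T_1]}\norm{\mathbf v}_\HH$ in $\XX$. Choose $\delta$ with $2\delta e^{LT_1}<\min\{1,\eps/2\}$. On $\Omega_\delta$ we subtract \eqref{eq:control} from \eqref{eq:mild} with $t_1=0$. Gr\"onwall's inequality and a continuity argument give
\[
\norm{\mathbf u(t)-\mathbf v(t)}_\HH\le2\delta e^{LT_1}\qquad\text{for }t\in[0,T_1]\cap[0,\tau^*).
\]
By the blowup alternative, $\tau^*>T_1$ almost surely on $\Omega_\delta$, and then $\norm{\mathbf u(T_1)-\mathbf u_1}_\HH<\eps$.
\end{proof}

To finish the proof of part ii), put $T=(T_2-T_1)/2$ and take $\eps$ from Theorem \ref{thm:stab}. By Proposition \ref{prop:irred}, the event
\[
\Omega':=\big\{\tau^*>T_1,\ \norm{\mathbf u(T_1)-\mathbf u_T(0)}_\HH<\eps\big\}\in\FF_{T_1}
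\]
has positive probability. Under $\PP(\,\cdot\mid\Omega')$, the process $\WW_{T_1+t}-\WW_{T_1}$ is a Brownian motion for the filtration $(\FF_{T_1+t})_{t\ge0}$, with the same law as $\WW$. By \eqref{eq:mild} and uniqueness, $\mathbf u(T_1+\cdot)$ is the maximal solution driven by this noise with data $\mathbf u(T_1)$, and its lifespan is $\tau^*-T_1$. Theorem \ref{thm:stab} yields a subset of $\Omega'$ of positive probability on which $T_1<\tau^*<T_2$ and \eqref{eq:profile} holds. The locally uniform convergence of the rescaled maps follows from $\XX\hookrightarrow L^\infty$ and the boundedness of $z_{T_1}$ on $[T_1,T_2]\times\R^n$. \qed

\end{document}
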